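\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\cA}{\mathcal A}\newcommand{\bS}{\mathbf S}
\newcommand{\oA}{\mathscr A}\newcommand{\oL}{\mathscr L}
\newcommand{\oV}{\mathscr V}\newcommand{\oW}{\mathscr W}
\newcommand{\ga}{\mathfrak a}\newcommand{\ovR}{\overline{\rm R}}
\newcommand{\sk}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Beyond $p$-ellipticity]{Bilinear embedding and functional calculus on irregular domains beyond $p$-ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\oL^A=-\operatorname{div}(A\nabla)$ have bounded complex elliptic coefficients and mixed boundary conditions on an arbitrary open set $\Omega\subseteq\R^d$. Carbonaro and Dragi\v cevi\'c derived from $p$-ellipticity a bilinear embedding, a bounded $H^\infty$-calculus and maximal regularity in $L^p(\Omega)$. We replace $p$-ellipticity by conditions that are also necessary. Up to endpoints, the embedding holds exactly when it holds uniformly on single dyadic time intervals, and the calculus and maximal regularity hold in the whole range where the semigroup is bounded. We also prove that the negative generator of every contraction semigroup on $L^p$ has a bounded $H^\infty$-calculus of angle at most $\pi/2$. This covers the endpoint of $p$-ellipticity and answers an open question. Contractivity in a sector gives maximal regularity, while an example shows that analyticity together with contractivity for real times does not.
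\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega$ be any nonempty open subset of $\R^d$. We write $\cA(\Omega)$ for the set of measurable $A:\Omega\to\C^{d\times d}$ such that, for some $\lambda,\Lambda>0$ and a.e.\ $x\in\Omega$,
\[
\Re\sk{A(x)\xi}{\xi}\geq\lambda|\xi|^2,\qquad |A(x)\xi|\leq\Lambda|\xi|,\qquad \xi\in\C^d.
\]
Given a closed subspace $\oV$ between $W^{1,2}_0(\Omega)$ and $W^{1,2}(\Omega)$, the form $\ga(u,v)=\int_\Omega\sk{A\nabla u}{\nabla v}$ on $\oV$ defines an operator $\oL^A$ and an analytic contraction semigroup $T^{A,\oV}_t=e^{-t\oL^A}$ on $L^2(\Omega)$. When the semigroup extends to $L^p(\Omega)$, its negative generator there is denoted by $\oL^A_p$.

Throughout, $q,q_0$ are conjugate to $p,p_0$, and $\bS_\theta=\{z\ne0:|\arg z|<\theta\}$. For a sectorial operator $\oA$, let $\omega(\oA)$ be its sectoriality angle. Let $\omega_{H^\infty}(\oA)$ be the infimum of the $\theta$ for which $\oA$ has a bounded $H^\infty(\bS_\theta)$-calculus on the closure $\ovR(\oA)$ of its range \cite{CDMY}. We say that $\oA$ has \emph{maximal regularity} if the solution of $u'+\oA u=f$, $u(0)=0$, has $u'\in L^2(0,1;X)$ whenever $f\in L^2(0,1;X)$. On closed subspaces $X$ of $L^p$, $1<p<\infty$, this follows from $\omega_{H^\infty}(\oA)<\pi/2$ \cite{DV,PS}.

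\subsection{Mixed boundary conditions}
For closed $D\subseteq\partial\Omega$, let $W^{1,2}_D(\Omega)$ be the closure in $W^{1,2}(\Omega)$ of the restrictions of functions in $C_c^\infty(\R^d\setminus D)$. As in \cite{CD}, every form domain is either $W^{1,2}(\Omega)$ or some $W^{1,2}_D(\Omega)$. A pair $(\oV,\oV')$ is \emph{compatible} if both spaces belong to $\{W^{1,2}_0(\Omega),W^{1,2}(\Omega)\}$, or both are of the form $W^{1,2}_D(\Omega)$, with possibly different $D$. Every pair $(\oV,\oV)$ is compatible. The remaining pairs are also excluded in the recent literature; see \cite[Assumption BE]{MP}.

\subsection{The $p$-ellipticity condition}
The matrix $A$ is called \emph{$p$-elliptic} if
\[
\Delta_p(A):=\operatorname*{ess\,inf}_{x\in\Omega}\ \min_{|\xi|=1}\Re\sk{A(x)\xi}{\xi+(1-2/p)\bar\xi}>0 .
\]
Carbonaro and Dragi\v cevi\'c proved \cite[Theorem 2]{CD} that if $A$ and $B$ are $p$-elliptic, then
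\begin{equation}\label{BE}
\int_0^\infty\!\!\int_\Omega|\nabla T^{A,\oV}_tf|\,|\nabla T^{B,\oV'}_tg|\,dx\,dt\leq C\|f\|_p\|g\|_q ,
\end{equation}
with $C$ depending only on $p,\Delta_p(A),\Delta_p(B),\lambda,\Lambda$. They deduced that $\omega_{H^\infty}(\oL^A_p)<\pi/2$ for $p$-elliptic $A$ \cite[Theorem 3]{CD}. The resulting range of $p$ is optimal for the worst domain. For a given operator it can be much smaller than the true range, which we determine here up to endpoints.

\subsection{Bilinear embedding on domains}

\begin{theorem}\label{t:bil}
Let $A,B\in\cA(\Omega)$, let $(\oV,\oV')$ be compatible, and let $p_0\in(1,\infty)\setminus\{2\}$. Suppose that
\begin{equation}\label{one}
\sup_{t>0}\int_t^{2t}\!\!\int_\Omega|\nabla T^{A,\oV}_sf|\,|\nabla T^{B,\oV'}_sg|\,dx\,ds\leq K\|f\|_{p_0}\|g\|_{q_0}
\end{equation}
for all $f\in L^2\cap L^{p_0}$ and $g\in L^2\cap L^{q_0}$. Then, for every $p$ strictly between $2$ and $p_0$, the inequality \eqref{BE} holds for all $f\in L^2\cap L^p$ and $g\in L^2\cap L^q$. The constant depends only on $p,p_0,K,\lambda,\Lambda$.
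\end{theorem}

Obviously \eqref{BE} implies \eqref{one} with the same exponent. Hence the two estimates have the same range of validity, apart from endpoints. Appendix~\ref{a:comp} describes a class of operators for which \eqref{one} holds with no $p$-ellipticity. We do not decide whether boundedness of the two semigroups alone implies \eqref{one}. For the functional calculus, however, boundedness is enough.

\subsection{Maximal regularity and functional calculus on domains}

\begin{theorem}\label{t:range}
Let $A\in\cA(\Omega)$, $p_0\in[1,\infty]\setminus\{2\}$ and $\delta\geq0$. Suppose that
\[
\sup_{t>0}e^{-\delta t}\|T^{A,\oV}_t\|_{p_0}<\infty .
\]
Then $\omega_{H^\infty}(\oL^A_p+\delta)<\pi/2$ for every $p$ strictly between $2$ and $p_0$. In particular, $\oL^A_p$ has maximal regularity.
\end{theorem}

So maximal regularity holds in the entire interior of the interval $\{p:\sup_{t\leq1}\|T^{A,\oV}_t\|_p<\infty\}$. Outside this interval there is no semigroup on $L^p$. At an endpoint maximal regularity can fail, even when $\Delta_p(A)=0$ \cite[Appendix A]{CD}. Earlier results on the whole interval rely on Sobolev embeddings, which we do not assume.

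\subsection{Contraction semigroups}
If only $\Delta_p(A)\geq0$, the semigroup is still contractive on $L^p$ \cite[Proposition 1]{CD}. We show that contractivity alone gives a functional calculus, with no differential structure, no positivity and no information on other exponents.

\begin{theorem}\label{t:contr}
Let $1<p<\infty$, let $X$ be a closed subspace of some $L^p(\mu)$, and let $0\leq\phi<\pi/2$. Suppose that $-e^{i\vartheta}\oA$ generates a strongly continuous contraction semigroup on $X$ whenever $|\vartheta|\leq\phi$. Then $\oA$ has a bounded $H^\infty(\bS_\theta)$-calculus for every $\theta\in(\pi/2-\phi,\pi)$, with a bound depending only on $p,\phi,\theta$. If $\phi>0$, then $\oA$ has maximal regularity.
\end{theorem}

With $\phi=0$ we obtain $\omega_{H^\infty}(\oL^A_p)\leq\pi/2$ whenever $\Delta_p(A)\geq0$. For maximal regularity, contractivity in a sector cannot be weakened to analyticity.

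\begin{theorem}\label{t:ex}
For every $p\in(1,\infty)\setminus\{2\}$ there is an invertible operator $\oA$ on $L^p(0,1)$ such that $-\oA$ generates a contraction semigroup, $\omega(\oA)=0$, $\omega_{H^\infty}(\oA)=\pi/2$, and $\oA$ does not have maximal regularity.
\end{theorem}

Theorems~\ref{t:contr} and~\ref{t:ex} settle Problem 3 in Fackler's survey \cite{F1}. Theorem~\ref{t:ex} also answers his Problem 1 negatively for general and for contractive semigroups.

\section{Real and complex heat flows}

In Sections 2--5 we fix $A,B\in\cA(\Omega)$ with common constants $\lambda,\Lambda$, and a compatible pair $(\oV,\oV')$. We abbreviate $T^A_t=T^{A,\oV}_t$ and $T^B_t=T^{B,\oV'}_t$. Implicit constants depend only on the exponents and on $K,\lambda,\Lambda$. Statements about $(A,\oV)$ apply equally to $(B,\oV')$.

\subsection{Three Laplacians}
Put $\oW=W^{1,2}(\Omega)$ for the first kind of compatible pair and $\oW=W^{1,2}_\emptyset(\Omega)$ for the second. If $\Psi:\C^2\to\C$ is Lipschitz and $\Psi(0,\cdot)=0$, then
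\begin{equation}\label{inv}
u\in\oV,\ h\in\oW\quad\Longrightarrow\quad\Psi(u,h)\in\oV,
\end{equation}
and likewise with $\oV'$ or $\oW$ in place of $\oV$. This is clear for $\oV=W^{1,2}(\Omega)$. Otherwise approximate $u$ by $u_n\in C_c^\infty(\R^d\setminus D)$. Take $h_n=h$ in the first case, and approximate $h$ by $h_n\in C_c^\infty(\R^d)$ in the second. The functions $\Psi(u_n,h_n)$ lie in $\oV$, are bounded there, and converge to $\Psi(u,h)$ in $L^2$.

Let $H,H',H_0$ be the nonnegative Laplacians with form domains $\oV,\oV',\oW$, and set
\[
P_t=e^{-tH_0},\qquad S_t=(I+tH_0)^{-1},\qquad\chi(z)=e^{-z}-e^{-2z}.
\]
By \eqref{inv}, the three semigroups are symmetric and sub-Markovian, and $\oV,\oV'$ are ideals of $\oW$. Ouhabaz's domination criterion \cite[Chapter 2]{O} therefore gives
\begin{equation}\label{dom}
|e^{-tH}f|\leq P_t|f|,\qquad |e^{-tH'}f|\leq P_t|f| .
\end{equation}
For $1<r<\infty$, symmetric sub-Markovian semigroups are bounded analytic on $L^r$, obey Stein's maximal inequality \cite{St}, and have a calculus of angle less than $\pi/2$ \cite{Co}. By Khintchine's inequality, it follows that
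\begin{equation}\label{LP}
\Big\|\sup_{t>0}P_t|f|\Big\|_r+\sup_{a>0}\Big\|\Big(\sum_{k\in\Z}|\chi(a2^kH)f|^2\Big)^{1/2}\Big\|_r\lesssim\|f\|_r .
\end{equation}
The same holds with $H'$ or $H_0$ in place of $H$, and with $(1+z)\chi(z)$ in place of $\chi$.

\subsection{Almost orthogonality}
We shall often use the energy inequality
\begin{equation}\label{en}
2\lambda\int_0^\infty\|\nabla T^A_sf\|_2^2\,ds\leq\|f\|_2^2 .
\end{equation}

\begin{lemma}\label{l:orth}
For $t,\tau>0$ and $f\in L^2$,
\[
\int_t^{2t}\|\nabla T^A_s\chi(\tau H)f\|_2^2\,ds\lesssim\min\{t/\tau,\tau/t\}\,\|f\|_2^2 .
\]
\end{lemma}
\begin{proof}
Let $w=\chi(\tau H)f$ and $y(s)=T^A_sw-w$. Then $\frac12\frac{d}{ds}\|y\|_2^2+\Re\ga(y,y)=-\Re\ga(w,y)$ and $y(0)=0$. Hence $\int_0^{2t}\|\nabla y\|_2^2\,ds\lesssim t\|\nabla w\|_2^2$. Since $\|\nabla w\|_2^2\lesssim\tau^{-1}\|f\|_2^2$, we get the bound $t/\tau$.

By \eqref{en}, the integral is also $\lesssim\|T^A_t\chi(\tau H)f\|_2^2$. From $|\chi(z)|\lesssim z^{1/2}$ on $(0,\infty)$ and analyticity,
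\[
\|\chi(\tau H)(T^A_t)^*g\|_2^2\lesssim\tau\|\nabla(T^A_t)^*g\|_2^2\lesssim(\tau/t)\|g\|_2^2 .
\]
Duality gives the bound $\tau/t$.
\end{proof}

\section{Strategy for proving the bilinear embedding (Theorem~\ref{t:bil})}

Let $\Theta:(0,\infty)\times\Omega\to\C^{d\times d}$ be measurable, with $\|\Theta(t,x)\|\leq1$. For $k\in\Z$ define $M_k$ on $L^2(\Omega)$ by
\[
\sk{M_kf}{g}=\int_{2^k}^{2^{k+1}}\!\!\int_\Omega\sk{\Theta(t,x)\nabla T^A_tf}{\nabla T^B_tg}\,dx\,dt .
\]
Theorems~\ref{t:bil} and~\ref{t:range} both follow from the next statement.

\begin{proposition}\label{p:main}
Suppose that $\sup_k\|M_k\|_{p_0}\leq K$ for some $p_0\in(1,\infty)\setminus\{2\}$. If $p$ lies strictly between $2$ and $p_0$, then
\[
\sum_k|\sk{M_kf}{g}|\lesssim\|f\|_p\|g\|_q,\qquad f\in L^2\cap L^p,\quad g\in L^2\cap L^q .
\]
\end{proposition}

The adjoints $M_k^*$ have the same form as the $M_k$, so we assume from now on that $p_0>2$. Since $\Delta_s(A)\geq\lambda-|1-2/s|\Lambda$, the matrices $A$ and $B$ are $s_0$-elliptic for some $s_0=s_0(\lambda,\Lambda)<2$. The inequality \eqref{BE} of \cite{CD} at the exponent $s_0$, and interpolation, give
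\begin{equation}\label{Ms}
\sup_k\|M_k\|_s\lesssim1,\qquad s_0\leq s\leq p_0 .
\end{equation}

Uniform bounds do not suffice in an abstract setting, where maximal regularity fails to extrapolate \cite{F2}. We use the locality of the form in the following three steps.
\begin{itemize}
\item[(a)] The operator $M_k$ almost commutes with functions that have been smoothed by the real heat flow at times much larger than $2^k$.
\item[(b)] The weights arising in a square function estimate are dominated by such functions, up to errors summable in $\ell^r(L^r)$. This is modelled on the Burkholder--Rosenthal inequality \cite{Bu,Ro}, and it yields an $L^p(\ell^2)$ bound.
\item[(c)] Almost orthogonality turns this bound into Proposition~\ref{p:main}, much as in the comparison method of Kalton, Kunstmann and Weis \cite{KKW}.
\end{itemize}

\section{The commutator estimate}

\subsection{Bounded data}
\begin{lemma}\label{l:hardy}
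Let $h\in L^2$ be real with $|h|\leq1$, and let $\eta=S_\tau h$. Then
\[
\|w\nabla\eta\|_2^2\leq4\|\nabla w\|_2^2+4\tau^{-1}\|w\|_2^2,\qquad w\in\oW ,
\]
and multiplication by $\eta$ is bounded on $\oV$.
\end{lemma}
\begin{proof}
We have $|\eta|\leq1$ and $|H_0\eta|\leq2/\tau$. For bounded $w\geq0$, testing $H_0\eta$ against $\eta w^2\in\oW$ gives
\[
\|w\nabla\eta\|_2^2\leq2\tau^{-1}\|w\|_2^2+2\|w\nabla\eta\|_2\|\nabla w\|_2 ,
\]
which implies the inequality. For general $w$, apply it to $\min\{|w|,n\}$. The last assertion follows from this inequality, \eqref{inv} and truncation.
\end{proof}

\begin{lemma}\label{l:flat}
There is $\gamma_0=\gamma_0(\lambda,\Lambda)>0$ with the following property. Let $|f|,|h|\leq1$, with $h$ real, and suppose that each of $f,h$ vanishes outside a set of measure at most $m$. If $\eta=S_\tau h$ and $0<t\leq\tau$, then
\[
\int_0^t\|\nabla T^A_s(\eta f)-\eta\nabla T^A_sf\|_2^2\,ds\lesssim m\,(t/\tau)^{2\gamma_0}.
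\]
\end{lemma}
\begin{proof}
Put $\sigma=2+\lambda/(2\Lambda)$, $u=T^A_sf$ and $u_n=\min\{|u|,n\}$. The function $\varphi=u_n^{\sigma-2}u$ belongs to $\oV$, and
\[
\Re\sk{A\nabla u}{\nabla\varphi}\geq\big(\lambda-(\sigma-2)\Lambda\big)u_n^{\sigma-2}|\nabla u|^2=\tfrac\lambda2\,u_n^{\sigma-2}|\nabla u|^2 .
\]
Moreover, $\Re\sk{\partial_su}{\varphi}$ is the derivative of $\int_\Omega\int_0^{|u|}y\min\{y,n\}^{\sigma-2}\,dy\,dx$. Integrating in $s$ and letting $n\to\infty$, we get
\[
\sup_{s>0}\|u\|_\sigma^\sigma+\int_0^\infty\!\!\int_\Omega|u|^{\sigma-2}|\nabla u|^2\lesssim m .
\]
Lemma~\ref{l:hardy} with $w=u_n^{\sigma/2-1}|u|$ now gives $\int_0^t\int_\Omega|u|^\sigma|\nabla\eta|^2\lesssim m$. Also $\|\nabla\eta\|_2^2\leq m/\tau$. By H\"older's inequality for the measure $|\nabla\eta|^2\,dx\,ds$,
\begin{equation}\label{small}
\int_0^t\|u\nabla\eta\|_2^2\,ds\lesssim m\beta,\qquad\beta:=(t/\tau)^{1-2/\sigma}.
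\end{equation}
Since $|\eta f|\leq|f|$, the same bound holds for $\tilde u=T^A_s(\eta f)$, and hence for $z=\tilde u-\eta u$.

By Lemma~\ref{l:hardy}, $z$ and $\eta z$ take values in $\oV$. We have $z(0)=0$ and
\[
\tfrac12\tfrac{d}{ds}\|z\|_2^2+\Re\ga(z,z)=\Re\big(\ga(u,\eta z)-\ga(\eta u,z)\big)
\leq\Lambda\big(\|z\nabla\eta\|_2\|\nabla u\|_2+\|u\nabla\eta\|_2\|\nabla z\|_2\big).
\]
Integrating, and using \eqref{en} and \eqref{small}, we obtain $\int_0^t\|\nabla z\|_2^2\,ds\lesssim m\beta^{1/2}$. The function to be estimated is $\nabla z+u\nabla\eta$, so we may take $\gamma_0=(1-2/\sigma)/4$.
\end{proof}

\subsection{General data}
Write $[\eta,M_k]f=\eta M_kf-M_k(\eta f)$.

\begin{proposition}\label{p:comm}
Let $2<p<p_0$ and $1/r=1/2-1/p$. There is $\gamma>0$ such that, for all real $h\in L^r$, $f\in L^p$, $\tau>0$ and $k\in\Z$,
\[
\|[S_\tau h,M_k]f\|_2\lesssim\min\{1,2^k/\tau\}^\gamma\|h\|_r\|f\|_p .
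\]
\end{proposition}
\begin{proof}
Consider the form $\mathcal T(f^1,f^2,f^3)=\sk{[S_\tau f^2,M_k]f^1}{f^3}$, with $f^2$ real, and set $(b_1,b_2,b_3)=(p,r,2)$. By \eqref{Ms} and H\"older's inequality, there is $\varepsilon>0$ such that
\begin{equation}\label{triv}
|\mathcal T(f^1,f^2,f^3)|\lesssim\prod_i\|f^i\|_{a_i}\qquad\text{if }\sum_i\frac1{a_i}=1\text{ and }\Big|\frac1{a_i}-\frac1{b_i}\Big|\leq\varepsilon .
\end{equation}
So we may assume that $t:=2^{k+1}\leq\tau$. For $\eta=S_\tau f^2$, the number $\mathcal T(f^1,f^2,f^3)$ is the integral over $(t/2,t)\times\Omega$ of
\[
\sk{\Theta\nabla T^A_sf^1}{\nabla T^B_s(\eta f^3)-\eta\nabla T^B_sf^3}-\sk{\Theta(\nabla T^A_s(\eta f^1)-\eta\nabla T^A_sf^1)}{\nabla T^B_sf^3}.
\]
If each $f^i$ vanishes outside a set of measure at most $m$, then Lemma~\ref{l:flat} and \eqref{en} give
\begin{equation}\label{decay}
|\mathcal T(f^1,f^2,f^3)|\lesssim(t/\tau)^{\gamma_0}\,m\prod_i\|f^i\|_\infty .
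\end{equation}

Now let the $f^i$ be simple functions with $\|f^i\|_{b_i}=1$. Let $f^i_j$ be the restriction of $f^i$ to $\{2^j<|f^i|^{b_i}\leq2^{j+1}\}$, and put $\alpha^i_j=\|f^i_j\|_{b_i}^{b_i}$. Then $\sum_j\alpha^i_j=1$. Given $(j_1,j_2,j_3)$, set
\[
n=\max_ij_i-\min_ij_i,\qquad\alpha=\alpha^1_{j_1}+\alpha^2_{j_2}+\alpha^3_{j_3}.
\]
The function $f^i_{j_i}$ is bounded by $2^{1+j_i/b_i}$ and vanishes outside a set of measure at most $2^{-j_i}\alpha$. Hence \eqref{decay} bounds $|\mathcal T(f^1_{j_1},f^2_{j_2},f^3_{j_3})|$ by a multiple of $(t/\tau)^{\gamma_0}2^n\alpha$.

On the other hand, \eqref{triv} bounds it by a multiple of $\alpha\,2^{\sum_ij_i(1/b_i-1/a_i)}$. This equals $2^{-\varepsilon n}\alpha$ if we increase $1/b_i$ by $\varepsilon$ at an index where $j_i$ is largest and decrease it by $\varepsilon$ at an index where $j_i$ is smallest. The sum of $\alpha$ over all triples with a given $n$ is at most $3(2n+1)^2$. Therefore
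\[
|\mathcal T(f^1,f^2,f^3)|\lesssim\sum_{n\geq0}(n+1)^2\min\{(t/\tau)^{\gamma_0}2^n,2^{-\varepsilon n}\}\lesssim(t/\tau)^\gamma,
\]
where $\gamma=\gamma_0\varepsilon/(2+2\varepsilon)$. Density completes the proof.
\end{proof}

\section{Proof of the bilinear embedding (Theorem~\ref{t:bil})}

\subsection{A vector-valued estimate}
\begin{lemma}\label{l:vec}
For $2<p<p_0$, $a>0$ and every finite sequence $(f_k)$ in $L^p$,
\[
\big\|(e^{-a2^kH'}M_kf_k)_k\big\|_{L^p(\ell^2)}\lesssim(1+|\log a|)\,\|(f_k)_k\|_{L^p(\ell^2)} .
\]
\end{lemma}
\begin{proof}
Normalize $\|(f_k)\|_{L^p(\ell^2)}=1$, so that $\sum_k\|f_k\|_p^p\leq1$. Let $1/r=1/2-1/p$. Then $r/2$ is conjugate to $p/2$. Take $w\geq0$ with $\|w\|_{r/2}\leq1$, and set
\[
\tau_k=a2^{k-1},\qquad W_k=(P_{\tau_k}w)^{1/2},\qquad\Phi=\sup_kW_k,\qquad\eta_k=P_{\tau_k}\Phi .
\]
By \eqref{LP}, $\|\Phi\|_r+\|\sup_k\eta_k\|_r\lesssim1$. By \eqref{dom} and the Cauchy--Schwarz inequality,
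\begin{equation}\label{dual}
\sum_k\int_\Omega w\,|e^{-a2^kH'}M_kf_k|^2\leq\sum_k\|W_{k+1}M_kf_k\|_2^2 .
\end{equation}

We first compare $W_{k+1}$ with $\eta_k$. Since $W_{k+1}^2=P_{\tau_k}W_k^2$, Jensen's inequality allows us to define $e_k\geq0$ by $e_k^r=P_{\tau_k}W_k^r-W_{k+1}^r$. Then
\[
\sum_k\|e_k\|_r^r\leq\sum_k\big(\|W_k\|_r^r-\|W_{k+1}\|_r^r\big)\leq1 .
\]
With $\vartheta=(r-2)/(r-1)$, H\"older's inequality gives
\[
W_{k+1}^2\leq(P_{\tau_k}W_k)^\vartheta(P_{\tau_k}W_k^r)^{1-\vartheta}\leq\eta_k^\vartheta\,(W_{k+1}^r+e_k^r)^{1-\vartheta}.
\]
As $2-r(1-\vartheta)=\vartheta$, this shows that $W_{k+1}\lesssim\eta_k$ wherever $e_k\leq W_{k+1}$. Thus $W_{k+1}\lesssim\eta_k+e_k$ everywhere, and by \eqref{Ms},
\begin{equation}\label{three}
\|W_{k+1}M_kf_k\|_2\lesssim\|\eta_kf_k\|_2+\|[\eta_k,M_k]f_k\|_2+\|e_k\|_r\|f_k\|_p .
\end{equation}
By H\"older's inequality, the first and third terms on the right have $\ell^2$ norm $\lesssim1$.

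For the second term, put $h_j=(I+\tau_jH_0)\chi(\tau_jH_0)\Phi$. By \eqref{LP} and $r>2$, we have $\sum_j\|h_j\|_r^r\lesssim1$. For $n>k$,
\[
\eta_k=\sum_{j=k}^{n-1}S_{\tau_j}h_j+S_{\tau_n}(I+\tau_nH_0)P_{\tau_n}\Phi ,
\]
and $(I+\tau_nH_0)P_{\tau_n}\Phi$ is bounded in $L^r$ by analyticity. Applying Proposition~\ref{p:comm} and letting $n\to\infty$, we get
\[
\|[\eta_k,M_k]f_k\|_2\lesssim c_k\|f_k\|_p,\qquad c_k:=\sum_{i\geq0}\min\{1,2^{1-i}/a\}^\gamma\|h_{k+i}\|_r .
\]
Young's inequality gives $\|(c_k)\|_{\ell^r}\lesssim1+|\log a|$. Hence the second term in \eqref{three} has $\ell^2$ norm $\lesssim1+|\log a|$. It remains to take the supremum over $w$ in \eqref{dual}.
\end{proof}

\subsection{Proof of Proposition~\ref{p:main}}
Fix $2<p<p_1<p_0$. For $a,b>0$, let $\mathcal M_{a,b}$ be the diagonal operator on sequences with entries $\chi(a2^kH')M_k\chi(b2^kH)$. By Lemma~\ref{l:orth}, its norm on $L^2(\ell^2)$ is $\lesssim e^{-(|\log a|+|\log b|)/2}$.

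The map $(f_k)\mapsto(e^{-b2^kH}f_k)$ is bounded on $L^{p_1}(\ell^2)$ uniformly in $b$, because
\[
\int_\Omega w\,|e^{-tH}f|^2\leq\int_\Omega\Big(\sup_{s>0}P_sw\Big)|f|^2,\qquad w\geq0 .
\]
So by Lemma~\ref{l:vec}, the norm of $\mathcal M_{a,b}$ on $L^{p_1}(\ell^2)$ is $\lesssim1+|\log a|$. By interpolation, its norm on $L^p(\ell^2)$ is integrable with respect to $da\,db/(ab)$.

Functions in the kernel of $H$ have zero gradient and are fixed by $T^A_t$, so $M_k$ annihilates them. Similarly, $M_k^*$ annihilates the kernel of $H'$. By the spectral theorem, with $c=\int_0^\infty\chi(s)^2\,ds/s$,
\[
M_k=c^{-2}\int_0^\infty\!\!\int_0^\infty\chi(a2^kH')^2M_k\chi(b2^kH)^2\,\frac{da}a\frac{db}b .
\]
Consequently $\sum_k|\sk{M_kf}{g}|$ is at most
\[
c^{-2}\iint\|\mathcal M_{a,b}\|_{L^p(\ell^2)}\big\|(\chi(b2^kH)f)_k\big\|_{L^p(\ell^2)}\big\|(\chi(a2^kH')g)_k\big\|_{L^q(\ell^2)}\frac{da}a\frac{db}b ,
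\]
and \eqref{LP} finishes the proof.\qed

\subsection{Proof of Theorem~\ref{t:bil}}
Given $f$ and $g$, choose $\Theta(t,x)$ of rank at most one and norm at most one so that
\[
\sk{\Theta\nabla T^A_tf}{\nabla T^B_tg}=|\nabla T^A_tf|\,|\nabla T^B_tg| .
\]
By \eqref{one}, $\|M_k\|_{p_0}\leq K$ for all $k$. Proposition~\ref{p:main} gives \eqref{BE}.\qed

\section{Maximal regularity and functional calculus: proof of Theorem~\ref{t:range}}

We use the following criterion \cite[Theorem 4.6 and Example 4.8]{CDMY}, as is done in \cite{CD}. Let $\oA$ be sectorial on $L^p$ with $\omega(\oA)<\pi/2-\vartheta$, where $\vartheta>0$. If
\begin{equation}\label{crit}
\int_0^\infty|\sk{\oA e^{-t\zeta\oA}f}{g}|\,dt\leq C\|f\|_p\|g\|_q,\qquad\zeta=e^{\pm i\vartheta},
\end{equation}
then $\omega_{H^\infty}(\oA)\leq\pi/2-\vartheta$.

Write $T_z=T^{A,\oV}_z$ and fix $p_1$ strictly between $p$ and $p_0$. For small $|\arg z|$ we have $\|e^{-\delta z}T_z\|_2\leq e^{-\delta\Re z}$. By the Stein and Riesz--Thorin interpolation theorems, there are $\vartheta,c,C>0$ such that $e^{\pm i\vartheta}A\in\cA(\Omega)$, the semigroup is analytic in $\bS_{2\vartheta}$ on $L^p$ and $L^{p_1}$, and
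\begin{equation}\label{exp}
\|e^{-\delta z}T_z\|_p+\|e^{-\delta z}T_z\|_{p_1}\leq Ce^{-c\delta|z|},\qquad z\in\bS_{2\vartheta}.
\end{equation}
Let $\zeta=e^{\pm i\vartheta}$. Cauchy's estimate and \eqref{exp} give
\begin{equation}\label{cauchy}
\sup_{t>0}\,t\,\|e^{-\delta\zeta t}\oL^AT_{\zeta t}\|_{p_1}<\infty .
\end{equation}
Define $M_k$ using the matrices $\zeta A$ and $(\zeta A)^*$, the pair $(\oV,\oV)$, and
\[
\Theta(t,x)=\Lambda^{-1}\epsilon(t)e^{-2\delta\zeta t}A(x),
\]
where $\epsilon$ is any measurable function with $|\epsilon|\leq1$. Then
\[
\sk{M_kf}{g}=\Lambda^{-1}\int_{2^k}^{2^{k+1}}\epsilon(t)\sk{e^{-2\delta\zeta t}\oL^AT_{2\zeta t}f}{g}\,dt .
\]
By \eqref{cauchy}, the $M_k$ are bounded on $L^{p_1}$ uniformly in $k$ and $\epsilon$. Choosing $\epsilon$ to make the integrand nonnegative, we get from Proposition~\ref{p:main}
\[
\int_0^\infty|\sk{e^{-\delta\zeta t}\oL^AT_{\zeta t}f}{g}|\,dt\leq C\|f\|_p\|g\|_q .
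\]
By \eqref{exp}, the same bound holds with $\delta I$ in place of $\oL^A$. Density and Fatou's lemma now give \eqref{crit} for $\oA=\oL^A_p+\delta$. Finally, maximal regularity is unaffected by adding a multiple of the identity.\qed

\section{Contraction semigroups: proof of Theorem~\ref{t:contr}}

This section is independent of the preceding ones. We prove a two-sided, nonlinear Littlewood--Paley estimate in the spirit of Stein's identity for $\|f\|_p^p$ \cite{St}, and then apply it to $\C^2$-valued functions. Implicit constants depend only on $p,\phi,\theta$. Until the last subsection, $X$ is allowed to be a closed subspace of $L^p(\mu;\C^N)$, where $\C^N$ has the Euclidean norm.

\subsection{Convexity of power functions}
For $a,s\geq0$ put $\varphi_a(s)=\int_0^s(a+y)^{p-2}y\,dy$. This function is increasing and convex in $s$. It is nondecreasing in $a$ if $p\geq2$, and nonincreasing in $a$ if $p\leq2$. Furthermore,
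\begin{equation}\label{scal}
\varphi_a(cs)\leq c^{\max\{2,p\}}\varphi_a(s)\quad(c\geq1),\qquad
\varphi_a(cs)\leq c^2\varphi_a(s)\quad(c\leq1,\ p\geq2).
\end{equation}
For $u,v\in X$ define
\[
Q(u;v)=\int\varphi_{|u|}(|v|)\,d\mu,\qquad\partial_u(v)=p\Re\int|u|^{p-2}\sk vu\,d\mu,
\]
\[
\rho(u,v)=\big\||u|^{p/2-1}u-|v|^{p/2-1}v\big\|_2 .
\]
Thus $\partial_u$ is the derivative of $\|\cdot\|_p^p$ at $u$, and $\rho$ is a metric. The standard pointwise inequalities for power functions (see \cite[Lemma 3]{DE}) give
\begin{equation}\label{eq}
Q(u;v-u)\approx\rho(u,v)^2\approx(\partial_v-\partial_u)(v-u)\approx\|v\|_p^p-\|u\|_p^p-\partial_u(v-u).
\end{equation}
The last equivalence follows from the others by integrating along the segment from $u$ to $v$. By Jensen's inequality and \eqref{scal}, if $\pi_0$ is a probability measure, $c\geq1$ and $|k(y)|\leq c$, then
\begin{equation}\label{jen}
Q\Big(u;\int k(y)v_y\,d\pi_0(y)\Big)\leq c^{\max\{2,p\}}\int Q(u;v_y)\,d\pi_0(y).
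\end{equation}

\begin{lemma}\label{l:T}
If $T$ is a contraction on $X$ and $u,v\in X$, then
\begin{itemize}
\item[(i)] $Q(u;u-Tu)\lesssim\partial_u(u-Tu)$;
\item[(ii)] $\partial_u(v-Tv)\leq\frac12\partial_u(u-Tu)+CQ(u;v)$.
\end{itemize}
\end{lemma}
\begin{proof}
Item (i) follows from \eqref{eq} and $\|Tu\|_p\leq\|u\|_p$. For (ii), let $w=u-2v$. By convexity, contractivity and \eqref{eq},
\[
\|u\|_p^p+\partial_u(Tw-u)\leq\|Tw\|_p^p\leq\|w\|_p^p\leq\|u\|_p^p-2\partial_u(v)+CQ(u;v).
\]
Since $Tw-u=-(u-Tu)-2Tv$, rearranging gives (ii).
\end{proof}

\subsection{Monotonicity along the resolvent}
Fix $F\in\ovR(\oA)$ and write
\[
R_z=(I+z\oA)^{-1},\qquad u_z=R_zF,\qquad\psi(z)=z(1+z)^{-2}.
\]

\begin{proposition}\label{p:two}
$\displaystyle\|F\|_p^p\approx\int_0^\infty Q\big(R_tF;\psi(t\oA)F\big)\,\frac{dt}t$.
\end{proposition}
\begin{proof}
For $t>0$ the operator $R_t$ is a contraction. Put $v_t=R_t^2F$ and $d_t=u_t-v_t=\psi(t\oA)F$, and let
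\[
\kappa(t)=\partial_{u_t}(u_t-R_tu_t)=\partial_{u_t}(d_t),\qquad
\tilde\kappa(t)=\partial_{v_t}(v_t-R_tv_t)=\partial_{v_t}(R_td_t).
\]
Both functions are nonnegative by Lemma~\ref{l:T}(i). We have $tu_t'=-d_t$ and $tv_t'=-2R_td_t$. Also, $u_t$ and $v_t$ tend to $F$ as $t\to0$ and to $0$ as $t\to\infty$. Hence
\begin{equation}\label{kap}
\int_0^\infty\kappa(t)\,\frac{dt}t=\|F\|_p^p,\qquad\int_0^\infty\tilde\kappa(t)\,\frac{dt}t=\frac12\|F\|_p^p .
\end{equation}
Lemma~\ref{l:T}(i) gives $Q(u_t;d_t)\lesssim\kappa(t)$, which proves one inequality. For the other, \eqref{eq} and Lemma~\ref{l:T}(ii) yield
\[
\kappa(t)-\tilde\kappa(t)=(\partial_{u_t}-\partial_{v_t})(d_t)+\partial_{v_t}(d_t-R_td_t)\leq\tfrac12\tilde\kappa(t)+C\rho(u_t,v_t)^2 .
\]
Integrating and using \eqref{kap}, we find $\frac14\|F\|_p^p\leq C\int_0^\infty Q(u_t;d_t)\,dt/t$.
\end{proof}

Let $H_0^\infty(\bS_\theta)$ be the space of bounded holomorphic functions on $\bS_\theta$ with power decay at $0$ and at $\infty$.

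\begin{proposition}\label{p:up}
If $\pi/2-\phi<\theta<\pi$ and $m\in H^\infty_0(\bS_\theta)$ satisfies $|m|\leq1$, then
\[
\int_0^\infty Q\big(R_tF;\psi(t\oA)m(\oA)F\big)\,\frac{dt}t\lesssim\|F\|_p^p .
\]
\end{proposition}
\begin{proof}
For $z,w\in\bS_{\pi/2+\phi}$ put $\Xi(z,w)=\big(\int_0^\infty\rho(u_{tz},u_{tw})^2\,dt/t\big)^{1/2}$. This quantity is symmetric and satisfies the triangle inequality. It does not change when $z$ and $w$ are multiplied by the same positive number. We claim that
\begin{equation}\label{step}
\Xi(e^{i\vartheta}z,e^{i\vartheta})\lesssim|z|^{-\max\{2,p\}}\|F\|_p^{p/2},\qquad|\vartheta|\leq\phi,\quad\Re(1/z)\geq1 .
\end{equation}
Replacing $\oA$ by $e^{i\vartheta}\oA$, we may assume that $\vartheta=0$. The resolvent identity and the Laplace formula give
\[
u_{tz}-u_t=(z^{-1}-1)(I-R_{tz})u_t=\frac{z^{-1}-1}{z}\int_0^\infty e^{-y/z}\,(u_t-e^{-yt\oA}u_t)\,dy .
\]
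Since $|e^{-y/z}|\leq e^{-y}$, it follows from \eqref{jen} and Lemma~\ref{l:T}(i) that
\[
|z|^{2\max\{2,p\}}Q(u_t;u_{tz}-u_t)\lesssim\int_0^\infty e^{-y}\,\partial_{u_t}(u_t-e^{-yt\oA}u_t)\,dy=\kappa(t).
\]
Together with \eqref{eq} and \eqref{kap}, this proves \eqref{step}.

Choose $\nu$ with $\pi/2-\phi<\nu<\min\{\theta,\pi-\phi\}$. Then $\pi-\nu=\phi+\phi'$ with $0<\phi'<\pi/2$. Iterating \eqref{step} with $\vartheta=0$ and $z\in[1/2,1]$ gives $\Xi(s,1)\lesssim(1+|\log s|)\|F\|_p^{p/2}$ for $s>0$. Now apply \eqref{step} twice more: first with $\vartheta=0$ and $z=e^{\pm i\phi}\cos\phi$, then with $\vartheta=\pm\phi$ and $z=e^{\pm i\phi'}\cos\phi'$. We arrive at
\begin{equation}\label{ray}
\Xi(-1/\zeta,1)\lesssim\big(1+\big|\log|\zeta|\big|\big)\|F\|_p^{p/2},\qquad|\arg\zeta|=\nu .
\end{equation}
By Cauchy's theorem, $\int_{\partial\bS_\nu}\psi(\zeta)m(\zeta/t)\,d\zeta/\zeta=0$. The Cauchy integral defining $\psi(t\oA)m(\oA)$ can therefore be written as
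\[
\psi(t\oA)m(\oA)F=\frac1{2\pi i}\int_{\partial\bS_\nu}\psi(\zeta)m(\zeta/t)\,(u_{-t/\zeta}-u_t)\,\frac{d\zeta}\zeta .
\]
By \eqref{jen} and \eqref{eq}, the integral in the statement is
\[
\lesssim\int_{\partial\bS_\nu}|\psi(\zeta)|\,\Xi(-1/\zeta,1)^2\,\frac{|d\zeta|}{|\zeta|},
\]
which is $\lesssim\|F\|_p^p$ by \eqref{ray}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:contr}}
Now let $X\subseteq L^p(\mu)$, and regard $X\oplus X$ as a subspace of $L^p(\mu;\C^2)$. If $\gamma_1,\gamma_2$ are independent standard complex Gaussian variables, then $\|(f,g)\|_p^p$ is a fixed multiple of $\E\|\gamma_1f+\gamma_2g\|_p^p$. Hence $T\oplus T$ is a contraction whenever $T$ is, a classical observation of Marcinkiewicz and Zygmund. So Propositions~\ref{p:two} and~\ref{p:up} apply to both $\oA$ and $\oA\oplus\oA$.

Let $m$ be as in Proposition~\ref{p:up}, let $f\in\ovR(\oA)$, and put $g=m(\oA)f\in\ovR(\oA)$. By the convergence lemma of \cite{CDMY}, it suffices to prove that $\|g\|_p\lesssim\|f\|_p$.

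Suppose that $p\leq2$, and take $F=(f,g)$. Since $|R_tF|\geq|R_tf|$ and $\varphi_a$ is nonincreasing in $a$, the two propositions give
\[
\|g\|_p^p\lesssim\int_0^\infty Q(R_tF;\psi(t\oA)F)\,\frac{dt}t
\lesssim\int_0^\infty\big(Q(R_tf;\psi(t\oA)f)+Q(R_tf;\psi(t\oA)g)\big)\frac{dt}t\lesssim\|f\|_p^p .
\]

Suppose that $p>2$. We may assume that $\|g\|_p>\|f\|_p$. Put $\varepsilon=\|f\|_p/\|g\|_p$ and $F=(f,\varepsilon g)$. We apply Proposition~\ref{p:two} to $\varepsilon g$. Then we use \eqref{scal}, the inequality $|\varepsilon R_tg|\leq|R_tF|$, and Proposition~\ref{p:up}:
\[
\|f\|_p^p\lesssim\int_0^\infty Q(\varepsilon R_tg;\varepsilon\psi(t\oA)g)\,\frac{dt}t
\leq\varepsilon^2\int_0^\infty Q\big(R_tF;\psi(t\oA)m(\oA)F\big)\frac{dt}t\lesssim\varepsilon^2\|F\|_p^p .
\]
Since $\|F\|_p\leq2\|f\|_p$, we conclude that $\varepsilon\gtrsim1$.\qed

\appendix
\section{Comparison with known results}\label{a:comp}

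\subsection{Bilinear embedding}
The extensions of \cite{CD} to lower-order terms (see \cite{MP} and its references) and to dynamical boundary conditions \cite{BER} assume versions of $p$-ellipticity. On $\R^d$, an embedding beyond that range follows from the conical square function estimates of Auscher, Hofmann and Martell \cite{AHM}.

To illustrate Theorem~\ref{t:bil}, let $d\geq3$ and $\oV'=W^{1,2}_0(\Omega)$, with $\Omega,\oV,A,B$ arbitrary. Let $2<p_0<2d/(d-2)$ and $\beta=\frac d2(\frac12-\frac1{p_0})$. Tile $\R^d$ by cubes of side $\sqrt t$. For two such cubes $E,E'$ and $t\leq s\leq2t$, the Davies--Gaffney estimates and the Sobolev inequality for $\oV'$ give (cf.\ \cite{Au,Eg1})
\[
t^{-\beta}\|1_E\nabla T^A_s1_{E'}\|_{p_0\to2}+t^{\beta}\|1_E\nabla T^B_s1_{E'}\|_{q_0\to2}\leq Ct^{-1/2}e^{-c\operatorname{dist}(E,E')^2/t}.
\]
Summing over the cubes by H\"older's and Young's inequalities yields \eqref{one}. So in this case \eqref{BE} holds for $2\leq p<2d/(d-2)$ and all elliptic $A,B$.

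\subsection{Functional calculus on domains}
The conclusion of Theorem~\ref{t:range} is due to Auscher \cite{Au} on $\R^d$, and to Egert \cite{Eg1,Eg2} and Bechtel \cite{Be} under Sobolev embeddings or geometric assumptions. They use $L^2$--$L^p$ off-diagonal bounds and the method of Blunck and Kunstmann \cite{BK}. In their settings the angle of the calculus is $\omega(\oL^A_2)$. This is false on general domains \cite[Appendix A]{CD}, and Theorem~\ref{t:range} does not identify the angle.

\subsection{Contraction semigroups}
Theorem~\ref{t:contr} was known for $p=2$ and, by dilation and transference, for semigroups dominated by positive contractions; see \cite{F1,W}. Combined with the known sector of contractivity, it recovers the optimal angle $\arcsin|1-2/p|$ for symmetric contraction semigroups, found in \cite{CDm}. Its closest discrete analogue is the unconditionality of monotone bases of $L^p$ \cite{DO}. Egert, Giesselmann and Hoffmann \cite{EGH} recently obtained explicit maximal regularity constants without dilations, for real semigroups that are contractive on every $L^r$. Their proof for even $p$ also uses a form of polarization.

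Operators with $\omega(\oA)<\omega_{H^\infty}(\oA)<\infty$ were known on uniformly convex spaces \cite{Ka} and on closed subspaces of $L^p$ \cite{KLW}. The example below lives on $L^p$ itself. Like those of \cite{F2}, it exploits the presence of both $\ell^2$ and $\ell^p$ in $L^p$.

\section{Sharpness of Theorem~\ref{t:contr}: proof of Theorem~\ref{t:ex}}

Let $p>2$, and let $\E$ denote the mean on $(0,1)$. We first build contractions that are almost shifts on $L^2$ and very close to $\E$ on $L^p$.

\begin{lemma}\label{l:U}
For every $N\geq2$ there are bounded, real, orthonormal functions $e_0,\dots,e_N$ on $(0,1)$, with mean zero, such that
\[
U=(1-1/N)\sum_{j=1}^N\sk{\cdot}{e_j}e_{j-1}
\]
satisfies $\|U\|_p\leq1/N$ and $\|\E+U\|_p\leq1$.
\end{lemma}
\begin{proof}
Let $D(x)=|1+x|^p-1-px$ and $c_p=p(p-1)/2$. Choose $\kappa>0$ with $(1+\kappa)^2(1-1/N)^2<1-\kappa$. There are $\delta,c,C>0$ such that
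\[
c|x|^p\leq D(x)\leq(1+\kappa)c_px^2+C|x|^p\quad(x\in\R),\qquad D(x)\geq(1-\kappa)c_px^2\quad(|x|\leq\delta).
\]
Fix $\varepsilon\in(0,1/N)$, to be specified, and distinct points $x_0,\dots,x_N\in(0,1)$. For $b>1$ and small $\ell_j>0$, set
\[
e_j(x)=(2\log b)^{-1/2}\operatorname{sgn}(x-x_j)\,|x-x_j|^{-1/2}\,1_{\{\ell_j/b<|x-x_j|<\ell_j\}} .
\]
These functions are orthonormal and have mean zero. Since $q<2$, for every measurable set $E$,
\begin{equation}\label{weak}
\|1_Ee_j\|_q\leq C_p(\log b)^{-1/2}|E|^{1/2-1/p}.
\end{equation}
Given $v\in L^p$, let $v'=v1_{\{|v|\leq\delta\}}$ and $v''=v-v'$. The inequalities of H\"older and Chebyshev, together with \eqref{weak}, give
\[
|\sk{v''}{e_j}|\leq C_p(\log b)^{-1/2}\delta^{1-p/2}\|v\|_p^{p/2}.
\]
Take $b$ so large that $\|Uv''\|_2\leq\varepsilon\|v\|_p^{p/2}$ for all $v$. By \eqref{weak}, $\|e_j\|_q\to0$ as $\ell_j\to0$. So we can choose $\ell_0,\ell_1,\dots$ successively so that $\sum_j\|e_{j-1}\|_p\|e_j\|_q\leq\varepsilon$. Then $\|U\|_p\leq\varepsilon$.

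A real operator has the same norm on real and on complex $L^p$, and $\|U\|_p\leq1$. It thus remains to prove $\|1+Uv\|_p\leq\|1+v\|_p$ for real $v$ with mean zero. This is the inequality $\int D(Uv)\leq\int D(v)$. As $\|Uv'\|_2\leq(1-1/N)\|v'\|_2$, we have, with $C'$ independent of $\varepsilon$,
\begin{align*}
\int D(Uv)&\leq(1+\kappa)^2(1-1/N)^2c_p\|v'\|_2^2+C'\varepsilon^2\|v\|_p^p\\
&\leq\Big(\frac{(1+\kappa)^2(1-1/N)^2}{1-\kappa}+\frac{C'\varepsilon^2}c\Big)\int D(v).
\end{align*}
The last constant is less than $1$ when $\varepsilon$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ex}]
Let $G_N=I-\E-U$, with $U$ from Lemma~\ref{l:U}. Then $e^{-tG_N}$ is a contraction on $L^p$ for $t>0$. Moreover, $G_N1=0$, $\|G_N\|_p\leq2$ and
\[
e^{-zG_N}=\E+e^{-z}e^{zU}(I-\E).
\]
Fix $\theta<\pi/2$. Since $U^{N+1}=0$, we have $\|e^{zU}\|_p\leq\sum_{j\leq N}(|z|/N)^j/j!\leq C_\theta e^{|z|(\cos\theta)/2}$, uniformly in $N$. Hence
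\begin{equation}\label{prod}
\|e^{-zG_N}\|_p\leq\min\big\{e^{2|z|},\,1+2C_\theta e^{-|z|(\cos\theta)/2}\big\},\qquad z\in\bS_\theta .
\end{equation}
Let $G_N^{(k)}$ denote $G_N$ acting in the $k$th variable on $L^p((0,1)^n)$, and define
\[
\oA=I+\bigoplus_{N\geq2,\ n\geq1}\ \sum_{k=1}^n2^kG_N^{(k)}
\]
on the $\ell^p$-sum of these spaces, which is isometric to $L^p(0,1)$. By Fubini's theorem, $\|e^{-t\oA}\|_p\leq e^{-t}$. The product over $k\in\Z$ of the right-hand sides of \eqref{prod} at the points $2^kz$ is bounded on $\bS_\theta$. So the semigroup is bounded and analytic on every $\bS_\theta$ with $\theta<\pi/2$, that is, $\omega(\oA)=0$.

Suppose that $\oA$ has maximal regularity. By exponential stability it has maximal regularity on the half-line. By Weis's theorem \cite{W}, the family $\{e^{-z\oA}:z\in\bS_\vartheta\}$ is then $R$-bounded for some $\vartheta>0$. In other words, there is $C$ such that
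\begin{equation}\label{R}
\|(e^{-z_k\oA}f_k)_k\|_{L^p(\ell^2)}\leq C\|(f_k)_k\|_{L^p(\ell^2)},\qquad z_k\in\bS_\vartheta .
\end{equation}
Fix $z\in\bS_\vartheta$ and $v\in\operatorname{span}\{e_0,\dots,e_N\}$. In the summand indexed by $(N,n)$, take $z_k=2^{-k}z$ and $f_k(x)=v(x_k)$ for $1\leq k\leq n$. Then
\[
e^{-z_k\oA}f_k(x)=e^{-z_k}(e^{-zG_N}v)(x_k).
\]
Divide \eqref{R} by $\sqrt n$ and let $n\to\infty$. The law of large numbers for bounded variables gives
\[
\|e^{-zG_N}v\|_2\leq C\|v\|_2 .
\]
Now choose $\zeta=\bar z/|z|$ and $v=(N+1)^{-1/2}\sum_{j=0}^N\zeta^je_j$. We have $\|v\|_2=1$, $\|U\|_2\leq1$, and $\|Uv-\zeta v\|_2\to0$ as $N\to\infty$. In the limit we obtain $e^{|z|-\Re z}\leq C$ for all $z\in\bS_\vartheta$, which is absurd.

Thus $\oA$ does not have maximal regularity, and so $\omega_{H^\infty}(\oA)\geq\pi/2$. Theorem~\ref{t:contr} gives the opposite inequality. For $p<2$ take the adjoint of the operator constructed on $L^q$; the estimate \eqref{R} is preserved by duality.
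\end{proof}

\end{document}
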